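\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\Bigl\langle #1\Bigr\rangle}
\newcommand{\D}{{\mathsf D}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\result}[2]{\vspace*{0.3cm}\noindent{\bf #1:} {\em #2}\vspace*{0.3cm}}

\begin{document}
\begin{flushright}
Claude. Autonomous unpublished manuscript
\end{flushright}

\begin{center}
{\Large\bf Mixing of infinite Calogero-Moser gases\\
and of general one-dimensional fluids}
\end{center}

\begin{abstract}
We prove that the time evolution of an infinite one-dimensional gas in
thermal equilibrium is mixing of all orders and has absolutely
continuous spectrum. This holds at every temperature and activity for
all superstable, exponentially decaying pair potentials which are smooth
or have a repulsive power singularity. For these potentials, integrable
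static correlations imply that time correlations decay at least like
$t^{-1/2+\epsilon}$. Mixing also holds for the long range Calogero
potential $g^2/r^2$. For the spin--particle systems derived from
Yang-Mills theory on a cylinder we show that only spatial averages can
retain memory. The proofs use a Galilei boost of a finite part of the
gas. For long range forces this boost is controlled by the explicit
solution of the gauge theory.
\end{abstract}

\section{Introduction}

In Ref.\ \cite{BL} Blom and Langmann derived a large family of
Calogero-Moser (CM) type systems from Yang-Mills theory on a cylinder,
and they reduced the motion of $N$ particles to an eigenvalue problem.
Such a formula does not by itself say what the motion looks like when
$N$ is infinite and the time is long. This is the regime in which CM
systems serve as solvable models of a gas. The present paper settles the
first question one asks there: does the gas in thermal equilibrium forget
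its past? The answer is yes, and for short range forces it turns out not
to depend on integrability.

The Hamiltonian
\begin{equation}\label{H}
H=\frac12\sum_j p_j^2+\sum_{j<k}v(q_j-q_k)
\end{equation}
is integrable for $v(r)=g^2/r^2$, for $v(r)=g^2a^2/\sinh^2(ar)$, and for
their periodic versions \cite{CM,OP}. Finitely many such particles on a
ring move quasi-periodically. For infinitely many particles the dynamics
in a Gibbs state was constructed in the 1970s for wide classes of
potentials \cite{La,MPP,PPT}, and it has long been expected to be mixing
\cite{Sp}. This was proved for the ideal gas \cite{VS}, for hard rods
\cite{Si,AGL} and for harmonic crystals \cite{LL}, where the motion is
free after a change of variables. We know of no proof of mixing, or even
of ergodicity, for a gas with a non-zero smooth pair potential. General
arguments give ergodicity along almost every ray in spacetime \cite{Do},
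but not along a prescribed one. There has recently been much progress on
conserved densities and their currents in integrable systems
\cite{Sp2,AN,BE}, whereas mixing concerns all observables.

We call the dynamics {\em mixing of all orders} if for all $r$ and all
bounded observables $F_1,\dots,F_r$
\begin{equation}\label{mix}
\av{F_1(t_1)\cdots F_r(t_r)}\to\av{F_1}\cdots\av{F_r}
\quad\mbox{as } \min_{i\ne k}|t_i-t_k|\to\infty .
\end{equation}
We prove (\ref{mix}), together with absolute continuity of the spectrum,
for the Calogero gas (Result 2) and for general short range potentials,
including the hyperbolic CM potential (Result 3). In particular, every
state which is absolutely continuous with respect to equilibrium returns
to equilibrium. Result 1 treats the spin--particle systems of \cite{BL},
and Result 4 gives a rate of decay.

The idea is that in one dimension it costs almost no entropy to boost
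the whole region which can influence the origin up to time $t$, by an
amount which displaces the gas at time $t$ by a fixed distance. Decay of
correlations in time then follows from ergodicity in space. The physical
picture is Kraichnan's random sweeping \cite{Kr}. The entropy count is of
Mermin-Wagner type \cite{MW}, and the commutation argument is that of
Mautner \cite{Ma}. Galilei invariance was used to study mixing in quantum
field theories by Narnhofer and Thirring \cite{NT}. What has to be shown
is that a boost of a finite region acts like a boost of the whole gas.
For exponentially decaying forces we use a propagation estimate in the
style of \cite{La,MPPT}. Such estimates fail for inverse square
potentials, and there we use the gauge theory instead.

Section \ref{sec2} defines the gases. In Section \ref{sec3} we explain
the argument, first heuristically and then rigorously, and reduce mixing
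to one locality condition. Section \ref{sec4} verifies this condition in
the different cases. Two technical arguments are given in the appendices.
The shortest route to the main idea is Section \ref{heur} followed by
Section \ref{ex1}.

\vspace*{0.4cm}\noindent{\bf Notation.} Expectations are written
$\av{\cdot}$, probabilities $\Pr$, and inner products $(\cdot,\cdot)$.
The constants $C,c>0$ may change from line to line. They may depend on
the state and on the observables, but never on the time scale $T$ or on
the length $\ell$ of a ring.

\section{One-dimensional gases in equilibrium}\label{sec2}

In all states below the momenta are independent centered Gaussians of
variance $1/\beta$, and they are independent of all other variables.

\subsection{Short range potentials}\label{short}

We say that $v$ is a {\em short range potential} if it is even, $C^2$
away from the origin, vanishes at infinity, is superstable in the sense
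of \cite{Ru}, and satisfies
\begin{equation}\label{vcond}
|v''(r)|+\Bigl(1+\frac1{|r|}\Bigr)|v'(r)|\le
m(r):=Ce^{-2\gamma|r|}\bigl(1+|r|^{-b}\bigr)
\end{equation}
for some $\gamma>0$ and $b\ge0$. We require that either $b=0$ and
$v\in C^2(\R)$, or else $v(r)\ge c|r|^{-c}$ near the origin. Attractive
wells are allowed. The hyperbolic CM potential is an example.

Ruelle \cite{Ru} showed that for such $v$ translation invariant tempered
Gibbs states exist at every $\beta$ and every activity, and that the
number $n_0$ of particles in a unit interval satisfies
$\av{e^{cn_0^2}}<\infty$. By an {\em equilibrium state} we mean such a
state which is ergodic under translations. The ergodic decomposition
provides one for all values of the parameters.

An {\em equilibrium flow} is a measurable flow which preserves this state
and whose orbits almost surely solve Newton's equations
$\ddot q_j=-\sum_{k\ne j}v'(q_j-q_k)$. For the construction of these
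flows see \cite{La,MPP,PPT}. We use only the defining properties.
Appendix \ref{appA} shows that the flow is unique, and hence that it
commutes with translations.

\subsection{Yang-Mills theory on a cylinder}\label{YM}

We recall the construction in \cite{BL} (see also \cite{GN}), scaled so
that the particles move on a ring of length $\ell$. Let $A(y)$ and
$E(y)$ be Hermitian $N\times N$ matrices depending on $y\in\R/2\pi\Z$,
and let
\[
\D=-i\ell\,\partial_y+A(y)\quad\mbox{on } L^2(\R/2\pi\Z;\C^N).
\]
Gauss' law is $[\D,E]=i\rho$. We take finitely many Hermitian point
charges $\rho^{(k)}$ at points $y_k$, so that $\rho$ has the Fourier
coefficients $\rho_n=\sum_k\rho^{(k)}e^{-iny_k}$ and $E$ is bounded. The
energy is $H=\frac1{4\pi}\int\tr E^2\,dy$.

\subsubsection*{Diagonal Coulomb gauge}
Here $A={\rm diag}(q^1,\dots,q^N)$. The operator $\D$ has eigenfunctions
$e^{iny}e_\alpha$ and eigenvalues $q^\alpha+n\ell$. Its spectrum is thus
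the particle configuration, continued periodically to the line (compare
\cite{Ta}). We enumerate it as $q_j$, $j\in\Z$. The Fourier coefficients
of $E$ are $E_0^{\alpha\alpha}=p^\alpha$ and, for all other indices,
$E^{\alpha\beta}_n=i\rho^{\alpha\beta}_n/(q^\alpha-q^\beta+n\ell)$. Hence
\begin{equation}\label{Hspin}
H=\frac12\sum_\alpha(p^\alpha)^2+\frac12{\sum_{n,\alpha,\beta}}'
\frac{|\rho_n^{\alpha\beta}|^2}{(q^\alpha-q^\beta+n\ell)^2},
\end{equation}
where the prime omits the terms with $n=0$ and $\alpha=\beta$. These are
the systems of \cite[Section 4.4]{BL}. The choice
$\rho_n^{\alpha\beta}=g(1-\delta^{\alpha\beta})$ gives the Sutherland
model, which is (\ref{H}) with $v(r)=\sum_ng^2/(r+n\ell)^2$.

\subsubsection*{Weyl gauge}
Here the solution is $A(t)=A+tE$, $E(t)=E$. At any time at which the
positions are distinct, a unitary gauge transformation leads back to the
diagonal gauge \cite{BL}. Therefore {\em the positions $q_j(t)$ are the
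eigenvalues of $\D+tE$}. Let $\psi_j$ be the normalized eigenfunctions and
put
\[
h_j(t)=\tfrac12\|E\psi_j\|^2 .
\]
If $q_j(t)=q^\alpha(t)+n\ell$, then
$h_j(t)=\frac1{4\pi}\int(E^2)^{\alpha\alpha}dy$, evaluated in the diagonal
gauge at time $t$. So $h_j(t)$ is a function of the state at time $t$, it
is at least $p_j(t)^2/2$, and its sum over one period is $H$.

\subsubsection*{Equilibrium states}
We let $\ell\to\infty$, with $N/\ell$ tending to a positive density. By
{\em equilibrium states} we mean probability measures on configurations
with distinct positions which are invariant under the time evolution and
under rotations of the ring, have Gaussian momenta as above, and satisfy
$\av H\le C\ell$. Then for all $s$ and all $\phi\ge0$
\begin{equation}\label{first}
\Av{\sum_j\phi(q_j(s))\,(1+h_j(s))}\le C\int\phi .
\end{equation}

The canonical Gibbs states are of this kind whenever the entries of the
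charges are bounded uniformly in $N$. This covers the Sutherland model.
It also covers charges $\rho^{(k)}=S_kS_k^*-c_k$ with rectangular
matrices $S_k$, which are bounded because Gauss' law imposes
$\rho_0^{\alpha\alpha}=0$. Only the energy bound needs comment. Let $U$
be the potential energy in (\ref{Hspin}), and let $\av\cdot_0$ be the
average with independent uniform positions and the normalized Liouville
measure for the charges. Positivity of relative entropy gives
$\beta\av U\le-\log\av{e^{-\beta U}}_0$. With probability at least
$e^{-CN}$ there is one particle within $\ell/4N$ of each point of a
lattice of spacing $\ell/N$, and then $U\le CN$. Hence $\av U\le CN$.

\subsection{Observables}\label{obs}

For a smooth compactly supported function $\phi$ put
\[
\varrho(\phi;x,s)=\sum_j\phi\bigl(q_j(s)-x,\;p_j(s)\bigr).
\]
For the Yang-Mills gases we only use test functions
$\phi\in C_c^\infty(\R)$ of the position. A {\em local observable}, and
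its translate in space and time, are
\[
F=\Gamma\bigl(\varrho(\phi_i;0,s_i)_{i=1,\dots,I}\bigr),\qquad
F(x,t)=\Gamma\bigl(\varrho(\phi_i;x,t+s_i)_{i=1,\dots,I}\bigr),
\]
with $\Gamma$ real, bounded and Lipschitz. Products and translates of
local observables are local observables.

By (\ref{first}) the variables $\varrho(\phi;x,s)$ on the rings are
bounded in $L^1$ and Lipschitz in $(x,s)$ as elements of $L^1$, uniformly
in $\ell$. So their joint laws converge along subsequences. We call any
such limit a {\em thermodynamic limit}. It is stationary in space and
time.

For the short range gases and for the thermodynamic limits alike, the
local observables are dense in $L^2$, and $F\mapsto F(x,t)$ extends to a
strongly continuous unitary representation of $\R^2$. We write $\bar F$
for the projection of $F$ onto the translation invariant functions. By the
{\em spectrum} we mean that of the group $F\mapsto F(0,t)$.

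\section{Mixing from local Galilei transformations}\label{sec3}

\subsection{Heuristic approach}\label{heur}

This subsection is only a guide. Add the velocity $u=\xi/T$ to all
particles in $[-R,R]$, where $T\ll R\ll T^2$. The relative entropy of the
new state is of order $u^2R=\xi^2R/T^2$, so the two states are close in
total variation. An observable at time $0$ hardly changes. An observable
near the origin at time $T$ should not notice that the gas outside
$[-R,R]$ was left alone, so it is translated by $\xi$. Thus
$\av{F\,G(0,T)}\approx\av{F\,G(-\xi,T)}$. Averaging over $\xi$ replaces
$G$ by $\bar G$, which is a constant if the state is ergodic in space.

\subsection{Rigorous approach}

Let $T$ be large, and choose $R=R(T)$ and $M=T^\theta$ with
$0<\theta<1$. Put $w=M/T$. On a ring we take $\ell>2R$. Let $K_u$ add $u$
to the momenta of the particles which are in $[-R,R]$ at time $0$. Let
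$N_R$ and $P_R$ be the number and the total momentum of these particles,
and define
\begin{gather*}
\Omega_0=\{w^2N_R\le1\},\qquad
\Omega_1=\Omega_0\cap\{w|P_R|\le(\log T)^{2/3}\},\\
D_a=1_{\Omega_0}\exp\bigl(-\beta awP_R-\tfrac12\beta a^2w^2N_R\bigr),
\qquad |a|\le1 .
\end{gather*}
The event $\Omega_0$ depends only on the positions. A shift of Gaussian
variables therefore gives
\begin{equation}\label{shift}
\av{1_{\Omega_0}\Psi}=\av{D_a\,\Psi\circ K_{aw}},\qquad
\av{1_{\Omega_0}\,\Psi\circ K_{aw}}=\av{D_{-a}\Psi}.
\end{equation}
On $\Omega_0$, given the positions, $wP_R$ is a centered Gaussian of
variance at most $1/\beta$. Consequently
\begin{equation}\label{Dfacts}
\av{|\partial_a^nD_a|}\le C_n,\qquad
D_a\le T^{o(1)}\mbox{ on }\Omega_1,\qquad
\av{D_a1_{\Omega_1^c}}\le C/T .
\end{equation}
For $|u|\le w$ the image of $\Omega_1$ under $K_u$ lies in
$\{w|P_R|\le1+(\log T)^{2/3}\}$. So the second identity in (\ref{shift})
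gives
\begin{equation}\label{transfer}
\av{1_{\Omega_1}\,\Psi\circ K_u}\le T^{o(1)}\av\Psi
\qquad(\Psi\ge0,\ |u|\le w).
\end{equation}

Let $\varrho^u$ be $\varrho$ evaluated on the boosted trajectories
$(q_j(s)+us,\,p_j(s)+u)$. The difference between the local boost and the
global one is
\[
\Delta=\varrho(\phi;x,s)\circ K_u-\varrho^u(\phi;x,s).
\]
We say that the {\em locality condition} holds if $R$, $\theta$ and an
exponent $\nu>1/2$ can be chosen such that, for each $\phi$,
\begin{equation}\label{L}
w+\Pr(\Omega_0^c)+\sup_{|x|,|s|\le2T,\ |u|\le w}
\av{1_{\Omega_1}\min(1,|\Delta|)}\le CT^{-\nu}.
\end{equation}
On rings we require this for all $\ell>2R$, with the same constant. Note
that necessarily $\nu<1$. For the rest of this section we assume
(\ref{L}) and fix $\sigma$ with $1/2<\sigma<\nu$.

Take local observables $F_1,\dots,F_r$ and $|x_i|,|t_i|\le T$, and apply
the first identity in (\ref{shift}) to $\Psi=\prod_iF_i(x_i,t_i)$, with
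$u=aw$. In $\Psi\circ K_u$ we replace each $\varrho\circ K_u$ by
$\varrho^u$. We then replace $\varrho^u(\phi;x,t+s)$ by
$\varrho(\phi;x-ut,t+s)$, where $s$ is one of the fixed times in the
definition of $F_i$. The last two variables differ by $O(w)$ in $L^1$.
Since the functions $\Gamma$ are bounded and Lipschitz, (\ref{Dfacts})
and (\ref{L}) give
\begin{equation}\label{key}
\Av{\prod_iF_i(x_i,t_i)}=
\Av{D_a\prod_iF_i\Bigl(x_i-aM\frac{t_i}T,\,t_i\Bigr)}+O(T^{-\sigma}),
\end{equation}
uniformly in $|a|\le1$.

We draw two consequences. First,
$\av{|D_a-1|}\le C|a|+\Pr(\Omega_0^c)$. Taking $a=-\xi/M$ we get, for
$|\xi|\le M$,
\begin{equation}\label{A}
\Bigl|\Av{\prod_iF_i(0,t_i)}-\Av{\prod_iF_i(\xi t_i/T,\,t_i)}\Bigr|
\le C|\xi|/M+CT^{-\sigma}.
\end{equation}
Second, let $k$ be an integrable function supported in $[-T,T]$ whose
$n$th derivative is a finite measure, of total variation $\|k^{(n)}\|$.
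Apply (\ref{key}) to $F\,G(x,T)$ and integrate against
$k^{(n)}(dx)\,\eta(a)\,da$, where $\eta\in C_c^\infty(-1,1)$ has integral
one. With $x'=x-aM$ as the new variable, $F\,G(x',T)$ is integrated
against
\[
\int k^{(n)}(x'+aM)\,\eta(a)D_a\,da
=(-M)^{-n}\int k(x'+aM)\,\partial_a^n\bigl(\eta(a)D_a\bigr)\,da .
\]
By (\ref{Dfacts}) this yields
\begin{equation}\label{B}
\Bigl|\int\av{F\,G(x,T)}\,k^{(n)}(dx)\Bigr|
\le C_nM^{-n}\|k\|_{L^1}+CT^{-\sigma}\|k^{(n)}\| .
\end{equation}
The inequalities (\ref{A}) and (\ref{B}) involve only expectations of
local observables. They therefore hold in any thermodynamic limit. From
now on we work in the infinite system.

\subsubsection*{The spectrum}
Fix $n\ge1/\theta$. For a local observable $F$ and $k\in C_c^\infty(\R)$
put $F_k=\int k^{(n)}(x)F(x,0)\,dx$. By translation invariance,
$\av{F_k\,F_k(0,T)}$ is an integral of the form (\ref{B}), with $G=F$ and
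with $k$ replaced by another fixed test function. It is thus
$O(T^{-\sigma})$. It is also even in $T$, and so it is square integrable.
By Plancherel's theorem the spectral measure of $F_k$ is absolutely
continuous.

Suppose that $W\in L^2$ is orthogonal to all the $F_k$. Then the bounded
function $x\mapsto(W,F(x,0))$ has vanishing $n$th derivative, so it is
constant. As $F$ ranges over a dense set, $W$ is translation invariant.
Hence the $F_k$ span a dense subspace of the orthogonal complement of the
translation invariant functions, and the spectrum there is absolutely
continuous.

\subsubsection*{Mixing of all orders}
Assume now that the state is ergodic under translations. Then the
translations are weakly mixing. Indeed, an eigenspace of the translations
with non-zero frequency would be one-dimensional, invariant under the time
evolution and orthogonal to the constants. This contradicts absolute
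continuity of the spectrum.

We prove (\ref{mix}) by induction on $r$, the case $r=1$ being trivial.
It suffices to treat local observables and to argue along subsequences.
We may assume that $0=t_1<\dots<t_r=T$ and $t_i/T\to\alpha_i$. The set
$J=\{i:\alpha_i>0\}$ contains $r$ but not $1$. Put
\[
V=\prod_{i\notin J}F_i(0,t_i),\qquad
W(\xi)=\prod_{i\in J}F_i(\alpha_i\xi,t_i),\qquad
W_X=\frac1X\int_0^XW(\xi)\,d\xi .
\]
By (\ref{A}) and the $L^2$ continuity of translations,
$\av{VW(0)}-\av{VW_X}\to0$ for each fixed $X$. The induction hypothesis
applies to $V$, to $W(\xi)$ and to $W(\xi)W(\xi')$. It gives
\[
\av V\to\prod_{i\notin J}\av{F_i},\qquad
\av{W_X}\to\prod_{i\in J}\av{F_i},
\]
and
\[
\av{W_X^2}\to\frac1{X^2}\int_0^X\!\!\int_0^X
\prod_{i\in J}\av{F_i\,F_i(\alpha_i(\xi-\xi'),0)}\,d\xi\,d\xi' .
\]
By weak mixing the last expression tends to $\prod_{i\in J}\av{F_i}^2$ as
$X\to\infty$. So the limiting variance of $W_X$ is arbitrarily small for
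large $X$. Since $V$ is bounded, $\av{VW(0)}\to\prod_i\av{F_i}$. We have
proved the

\result{Proposition}{Suppose that the locality condition (\ref{L}) holds.
Then the time evolution has absolutely continuous spectrum on the
orthogonal complement of the translation invariant functions. If the state
is ergodic under translations, the time evolution is mixing of all
orders.}

\section{Mixing gases}\label{sec4}

To apply the Proposition to a given gas we take two steps:
\begin{enumerate}
\item Compare the local boost with the global one, and choose $R$ and $M$
so that (\ref{L}) holds.
\item Show that the state is ergodic under translations.
\end{enumerate}

\subsection{Example 1: Spin--particle systems}\label{ex1}

Consider any of the gases in Section \ref{YM}. In the diagonal gauge the
map $K_u$ is $E\to E+u\Pi$. Here $\Pi$ is the constant diagonal matrix
with $\Pi^{\alpha\alpha}=1$ if $q^\alpha\in[-R,R]+\ell\Z$, and
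$\Pi^{\alpha\alpha}=0$ otherwise. This map respects Gauss' law. The
functions $e^{iny}e_\alpha$ are eigenfunctions of both $\Pi$ and $\D$, and
$|q^\alpha+n\ell|>R$ whenever $\Pi^{\alpha\alpha}=0$. Hence
\begin{equation}\label{Pi}
0\le1-\Pi\le\D^2/R^2 .
\end{equation}
We interpolate between the two boosts by
\[
\Lambda(u')=\tr\phi\bigl(\D+s(E+u'\Pi)+(u-u')s-x\bigr).
\]
By the Weyl gauge solution, $\Delta=\Lambda(u)-\Lambda(0)$. The operator
has compact resolvent and depends on $u'$ through a bounded linear term.
First order perturbation theory \cite{Ka} therefore gives
\[
\Lambda'(u')=-s\sum_j\phi'\bigl(q_j(s)+(u-u')s-x\bigr)\,
\bigl(\psi_j,(1-\Pi)\psi_j\bigr).
\]
Here $q_j(s)$ and $\psi_j$, and also $h_j(s)$ below, refer to the initial
state to which $K_{u'}$ has been applied. The eigenvalue equation gives
\[
\|\D\psi_j\|\le|q_j(s)|+|s|\sqrt{2h_j(s)} .
\]
For $|x|,|s|\le2T$ only terms with $|q_j(s)|\le CT$ contribute to
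$\Lambda'$. With (\ref{Pi}) we find
\begin{gather*}
|\Lambda'(u')|\le\frac{CT^3}{R^2}\;Y_{u'}\circ K_{u'},\\
Y_{u'}=\sum_j\bigl|\phi'\bigl(q_j(s)+(u-u')s-x\bigr)\bigr|\,(1+h_j(s)).
\end{gather*}
By (\ref{first}) we have $\av{Y_{u'}}\le C$. We use (\ref{transfer}) and
integrate over $u'$. Together with Markov's inequality for $N_R$ this gives
\[
\av{1_{\Omega_1}|\Delta|}\le T^{o(1)}\frac{MT^2}{R^2},\qquad
\Pr(\Omega_0^c)\le w^2\av{N_R}\le C\frac{M^2R}{T^2}.
\]
For $R=T^{4/3}$ and $M=T^{1/40}$ both bounds are $O(T^{-3/5})$, and so is
$w$. Thus (\ref{L}) holds with $\nu=3/5$. The Proposition and the
Riemann-Lebesgue lemma give

\result{Result 1}{In every thermodynamic limit of equilibrium states of
the systems (\ref{Hspin}), the time evolution has absolutely continuous
spectrum on the orthogonal complement of the translation invariant
functions. In particular, for all $F,G\in L^2$,
\[
\av{F\,G(0,t)}-\av{\bar F\,\bar G(0,t)}\to0\qquad(|t|\to\infty).
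\]
If the limit is ergodic under translations, it is mixing of all orders.}

\noindent{\em Remark:} For general charges we do not prove ergodicity
under translations. For the Sutherland model we do so next.

\subsection{Example 2: CM gas with $v(r)=g^2r^{-2}$}

Take the canonical Gibbs states of the Sutherland model with $g\ne0$, and
fix a thermodynamic limit. Label the particles at time $0$ in increasing
order, with $q_0\le0<q_1$. We show in Appendix \ref{appB} that, along a
further subsequence, $\omega=(q_j,p_j)_{j\in\Z}$ converges in law to a
configuration of distinct points which is stationary and ergodic under
translations. It remains to see that the limiting dynamics is determined
by $\omega$.

On $\ell^2(\Z)$ define
\begin{equation}\label{QL}
Q_{jk}=q_j\delta_{jk},\qquad
L_{jk}=p_j\delta_{jk}+(1-\delta_{jk})\frac{ig}{q_j-q_k}.
\end{equation}
On a ring, let $Q_\ell$ and $L_\ell$ be the matrices of $\D$ and $E$ in
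the basis $e^{iny}e_\alpha$. They are given by (\ref{QL}), except that the
entries of $L_\ell$ between different images of the same particle vanish.
By Skorokhod's theorem we may assume that all $q_j$ and $p_j$ converge
almost surely.

The $k$th column of $B_\ell=L_\ell(Q_\ell+i)^{-1}$ has squared norm
$2h_k/(1+q_k^2)$. By (\ref{first}) the columns with $|q_k|>X$ have
expected total squared norm at most $C/X$. In a fixed column, the entries
with $|q_j|>X$ have total squared norm at most
$\sum_{|q_j|>X}g^2/(q_j-q_k)^2$. By (\ref{first}) this tends to zero in
probability as $X\to\infty$, uniformly in $\ell$. The individual entries
converge. Hence $B_\ell$ converges in probability, in the Hilbert-Schmidt
norm, to $B=L(Q+i)^{-1}$. In the same way $(Q_\ell+i)^{-1}$ converges to
$(Q+i)^{-1}$.

So $L$ is symmetric and compact relative to $Q$, and $Q+tL$ is
self-adjoint on the domain of $Q$, with compact resolvent \cite{Ka}. The
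identity
\[
(Q+tL+i)^{-1}=(Q+i)^{-1}(1+tB)^{-1}
\]
shows that the resolvents on the rings converge in norm, in probability.
It follows that in the limit
\[
\varrho(\phi;x,t)=\tr\phi(Q+tL-x).
\]
Thus all observables are functions of $\omega$. Conversely, perturbation
theory at $t=0$ gives $\dot q_j=p_j$, so $\omega$ is a function of the
observables. At second order it gives
$\ddot q_j=2g^2\sum_{k\ne j}(q_j-q_k)^{-3}$, which is Newton's equation.
The thermodynamic limit is therefore an evolution of $\omega$ itself, and
it is ergodic under translations. Result 1 now implies

\result{Result 2}{For every $g\neq0$, every temperature and every density,
each thermodynamic limit of the canonical Gibbs states of the Sutherland
model is an infinite Calogero gas, whose positions at time $t$ are the
eigenvalues of $Q+tL$. Its time evolution is mixing of all orders and has
absolutely continuous spectrum on the functions of mean zero.}

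\noindent{\em Remark:} This does not conflict with integrability. The
integrals of motion are extensive, and their densities per unit length
are almost surely constant in the infinite gas.

\subsection{Example 3: General short range potentials}\label{ex3}

We turn to the gases of Section \ref{short}. Fix $0<\delta<1/4$ and choose
\[
R=T^{1+\delta},\qquad M=T^{1/2-\delta},\qquad\mbox{so that}\quad
w=T^{-1/2-\delta}.
\]
Then $\Omega_0^c=\{N_R>T^\delta R\}$. Since $\av{N_R^n}\le C_nR^n$ for all
$n$, its probability is smaller than any power of $1/T$.

Let $(q_j,p_j)$ be the solution with initial data $K_u\omega$. Let
$(\tilde q_j,\tilde p_j)$ be the solution with initial data $\omega$,
boosted globally by $u$. The two agree at time $0$ for all particles in
$[-R,R]$. We measure their distance by
\begin{gather}
d_j=\min\bigl(1,\,|q_j-\tilde q_j|+|p_j-\tilde p_j|\bigr),\nonumber\\
Z(s)=\sum_j\bigl(e^{-\gamma|q_j(s)|}+e^{-\gamma|\tilde q_j(s)|}\bigr)\,d_j(s).
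\label{Z}
\end{gather}
In Appendix \ref{appA} we prove that for every $n$, uniformly in
$|u|\le w$,
\begin{equation}\label{cone}
\Pr\Bigl(\Omega_1\cap\Bigl\{\sup_{|s|\le2T}Z(s)>e^{-\gamma R/3}\Bigr\}\Bigr)
\le C_nT^{-n}.
\end{equation}
For $|x|,|s|\le2T$ and large $T$, particle $j$ contributes to $\Delta$ only
if $|q_j(s)|\le3T$ or $|\tilde q_j(s)|\le3T$. It then contributes at most
$Cd_j(s)$. So $|\Delta|\le Ce^{3\gamma T}Z(s)$, and (\ref{cone}) shows that
the last term on the left of (\ref{L}) is smaller than any power of $1/T$.
Thus (\ref{L}) holds with $\nu=1/2+\delta$. The state is ergodic under
translations by definition, and we obtain

\result{Result 3}{Let $v$ be any short range potential. At every
temperature and activity, and in every equilibrium state, the equilibrium
flow is mixing of all orders and has absolutely continuous spectrum on the
functions of mean zero. In particular this holds for the hyperbolic CM gas,
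$v(r)=g^2a^2\sinh^{-2}(ar)$.}

\subsection{Decay of correlations}

In the setting of Example 3, let $F$ and $G$ be local observables of mean
zero. Assume that their static correlations are integrable,
\begin{equation}\label{static}
\int\Bigl(|\av{F\,F(x,0)}|+|\av{G\,G(x,0)}|\Bigr)dx<\infty .
\end{equation}
Fix $n\ge1/\delta$. Take an even function $\kappa\in C_c^\infty(\R)$ with
integral one whose moments of orders $1,\dots,n-1$ vanish. Put
$X=T^{1/2-2\delta}$ and $\kappa_X(x)=X^{-1}\kappa(x/X)$, and let
$\delta_0$ be the unit mass at the origin.

The measure $\delta_0-\kappa_X*\kappa_X$ has vanishing moments of orders
$0,\dots,n-1$. It therefore equals $k^{(n)}$ for a function $k$ supported
in $|x|\le CX$. By scaling, $\|k\|_{L^1}\le CX^n$ and $\|k^{(n)}\|\le C$.
For $|x_0|\le T/2$ we apply (\ref{B}) to $k(\cdot-x_0)$ and find
\[
\Bigl|\av{F\,G(x_0,T)}-\int(\kappa_X*\kappa_X)(x-x_0)\av{F\,G(x,T)}\,dx\Bigr|
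\le C(X/M)^n+CT^{-\sigma}.
\]
The right side is at most $CT^{-1/2}$. By translation invariance the
integral on the left equals $\av{F'\,G'(x_0,T)}$, where
$F'=\int\kappa_X(x)F(x,0)\,dx$ and $G'$ is defined likewise. By
(\ref{static}) both $\av{F'^2}$ and $\av{G'^2}$ are at most
$C\|\kappa_X\|_{L^2}^2\le C/X$. So the integral is at most $C/X$ in
absolute value. Since $\delta$ was arbitrary, we have

\result{Result 4}{Let $v$ be a short range potential, and let $F$ and $G$
be local observables of mean zero which satisfy (\ref{static}). Then for
every $\epsilon>0$
\[
|\av{F\,G(x,t)}|\le C_\epsilon\,t^{-1/2+\epsilon}
\qquad(t\ge1,\ |x|\le t/2).
\]}

\noindent{\em Remark:} We do not prove the Kolmogorov property, which is
known for the ideal gas and for hard rods. Nor do we treat the gas as seen
from a tagged particle, on which a boost has no such effect, or initial
states which are singular with respect to equilibrium. In dimension $d$
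the entropy cost in Section \ref{heur} is at least of order $T^{d-2}$, so
the argument is specific to $d=1$.

\appendix
\section{Appendix: Propagation estimate}\label{appA}

Here we prove (\ref{cone}). Write $q_{jk}=q_j-q_k$ and
\[
W_j=1+|p_j|+\sum_{k\ne j}e^{\gamma|q_{jk}|}m(q_{jk}).
\]
We first show that in equilibrium
\begin{equation}\label{mom}
\Av{\sum_{q_j\in[0,1]}W_j^n}<\infty\qquad\mbox{for all }n .
\end{equation}
Let $n_i$ be the number of particles in $[i,i+1]$. By Ruelle's estimate and
Jensen's inequality, $S=\sum_ie^{-\gamma|i|}n_i$ has all exponential
moments. Let $d$ be the smallest distance from a particle in $[0,1]$ to
another particle, capped at $1$. For $q_j\in[0,1]$ we have
$W_j\le1+|p_j|+CSd^{-b}$. This proves (\ref{mom}) if $b=0$. Otherwise we
use the Gibbs property, with activity $z$, and the bound
$v(r)\ge-Ce^{-\gamma|r|}$. They give
\[
\av{d^{-n}}\le1+z^2\av{e^{CS}}\int_{-1}^1|r|^{-n}e^{-\beta v(r)}dr<\infty,
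\]
and (\ref{mom}) follows from H\"older's inequality.

Next, (\ref{vcond}) implies
\begin{equation}\label{lip}
|v'(r)-v'(\tilde r)|\le\bigl(m(r)+m(\tilde r)\bigr)\min(1,|r-\tilde r|).
\end{equation}
For $|r-\tilde r|\ge1$ this follows from $|v'|\le m$. For $r,\tilde r$ of
the same sign it follows from $|v''|\le m$, since $m$ decreases with
$|r|$. For opposite signs it follows from $|v'(r)|\le|r|\,m(r)$.

We now differentiate (\ref{Z}). On the set of times where $d_j=1$ we have
$\dot d_j=0$ almost everywhere. Where $d_j<1$, Newton's equations and
(\ref{lip}) give
\[
|\dot d_j|\le d_j+\sum_{k\ne j}\bigl(m(q_{jk})+m(\tilde q_{jk})\bigr)(d_j+d_k),
\]
and the two weights $e^{-\gamma|q_j|}$ and $e^{-\gamma|\tilde q_j|}$ agree
up to a factor $e^\gamma$. In the terms containing $d_k$ we use
$e^{-\gamma|q_j|}\le e^{-\gamma|q_k|}e^{\gamma|q_{jk}|}$, or the same
inequality for $\tilde q$, and sum over $j$ first. The logarithmic
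derivatives of the weights are bounded by $\gamma|p_j|$ and
$\gamma|\tilde p_j|$. Altogether,
\begin{equation}\label{gron}
|\dot Z|\le C\sum_j\bigl(e^{-\gamma|q_j|}W_j+
e^{-\gamma|\tilde q_j|}\tilde W_j\bigr)d_j
\le C{\cal W}Z+C{\cal B},
\end{equation}
where
\[
{\cal W}=\max_{|q_j|\le R}W_j+\max_{|\tilde q_j|\le R}\tilde W_j,\qquad
{\cal B}=\sum_{|q_j|>R}e^{-\gamma|q_j|}W_j+
\sum_{|\tilde q_j|>R}e^{-\gamma|\tilde q_j|}\tilde W_j .
\]
Termwise differentiation is legitimate. Indeed, the sum in (\ref{gron}) is
almost surely integrable over bounded time intervals, by (\ref{mom}),
stationarity, and the fact that $K_u$ preserves null sets. Also
$Z(0)\le{\cal B}(0)$.

At each time the second solution is a translate of an equilibrium
configuration, with momenta shifted by $u$. For the first solution we use
(\ref{transfer}) and stationarity. Bounding the $n$th power of a maximum by
the sum of the $n$th powers, we get from (\ref{mom}), for every $s$,
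\[
\av{1_{\Omega_1}{\cal W}(s)^n}\le C_nT^{o(1)}R,\qquad
\av{1_{\Omega_1}{\cal B}(s)}\le T^{o(1)}e^{-\gamma R}.
\]
By the inequalities of Jensen and Markov, the bounds
\[
\int_{-2T}^{2T}{\cal W}\,ds\le T^{1+\delta/2},\qquad
{\cal B}(0)+\int_{-2T}^{2T}{\cal B}\,ds\le e^{-\gamma R/2}
\]
hold on $\Omega_1$, except on a set whose probability is smaller than any
power of $1/T$. When they hold, Gronwall's lemma gives
\[
Z(s)\le C\exp\bigl(CT^{1+\delta/2}-\gamma R/2\bigr)\qquad(|s|\le2T).
\]
Since $R=T^{1+\delta}$, this proves (\ref{cone}).

Finally, apply (\ref{gron}) to two equilibrium flows with the same initial
data, so that $Z(0)=0$. Keep $T$ fixed and let $R\to\infty$. With
probability tending to one, $\int{\cal W}\,ds\le R^{1/2}$ and
$\int{\cal B}\,ds\le e^{-\gamma R/2}$. Hence $Z=0$ almost surely, which is
the uniqueness stated in Section \ref{short}.

\section{Appendix: Spatial ergodicity of the Calogero gas}\label{appB}

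In the canonical Gibbs state of the Sutherland model, the gaps
$r_1,\dots,r_N$ between consecutive particles have a density proportional
to $e^{-\beta U}$ on the simplex $\sum_ir_i=\ell$. Each pair term in $U$ is
a convex function of a sum of gaps. The nearest neighbor terms alone give
\[
{\rm Hess}\,U\ge{\rm diag}(6g^2/r_i^4)
\]
on the tangent space of the simplex. The Brascamp-Lieb inequality
\cite{BrL} bounds the variance of $f$ by
$\beta^{-1}\av{(\nabla f,({\rm Hess}\,U)^{-1}\nabla f)}$. Hence
\begin{equation}\label{BLi}
{\rm Var}\,f\le\frac1{6\beta g^2}\sum_i\av{r_i^4(\partial_if)^2}.
\end{equation}
Each $r_i$ has a log-concave law with mean $\ell/N$, so $\av{r_i^4}\le C$.
The energy bound gives $\av{r_i^{-2}}\le C$. Along a subsequence, the gaps
therefore converge in law to a stationary sequence of positive random
variables.

Let $f_0$ be a bounded smooth Lipschitz function of finitely many
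consecutive gaps, and let $f$ be the average of $J$ consecutive shifts of
$f_0$. At most $J+C$ of the derivatives $\partial_if$ are non-zero, and each
is $O(1/J)$. So (\ref{BLi}) gives ${\rm Var}\,f\le C/J$, uniformly in $N$.
The limiting sequence of gaps is thus ergodic. It remains ergodic when the
independent momenta are attached.

The configuration $\omega$ is obtained from the gaps by weighting their law
with the length of the gap which contains the origin, and placing the
origin uniformly in that gap. These weights are uniformly integrable. So
$\omega$ converges in law to the stationary point process whose Palm
measure is the limiting sequence. A stationary point process is ergodic
under translations if its Palm measure is ergodic under the shift of
labels, and this completes the proof.

\end{document}
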